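\documentclass[a4paper,11pt]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=28mm]{geometry}

\swapnumbers
\theoremstyle{definition}
\newtheorem*{thmplain}{Theorem}
\newtheorem*{corplain}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{hypotheses}[thm]{Hypotheses}
\newtheorem{examples}[thm]{Examples}
\newtheorem{rk}[thm]{Remark}
\newenvironment{liste}{\begin{enumerate}[label=(\alph*)]}{\end{enumerate}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
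\newcommand{\fa}{\mathfrak{a}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\exprod}{\bigwedge\nolimits}
\newcommand{\bidual}{\bigcap\nolimits}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\den}{den}

\title{On the denominators of higher-rank Euler systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Euler systems of rank at least two, in the sense originally proposed by Perrin-Riou, are trivial for a large class of irreducible $p$-adic representations. More precisely, we show that a non-zero Euler system with values in exterior biduals has denominators, relative to the exterior powers, that grow like a power of the degree along a sequence of fields. This disproves Perrin-Riou's existence conjecture in its formulation by exterior powers. We also give applications to Beilinson--Flach elements and to Stark elements.
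\end{abstract}

\tableofcontents

\section{Introduction}

Cyclotomic units, elliptic units and Kato's zeta elements all belong to Galois representations whose global cohomology has generic rank one. For a general $p$-adic representation $T$ of a number field $K$, the expected rank is instead
\[
d_-(T)=\sum_{v\mid\infty}\operatorname{rank}H^0(K_v,T^*(1)).
\]
In 1998 Perrin-Riou \cite{PR98} proposed that the right substitute for a classical Euler system is a norm-compatible family of elements in the \textit{exterior powers} of cohomology. She conjectured that every representation coming from geometry has such a system of rank $d_-(T)$ that is related to its $L$-values. We refer to \cite[Conj.~4.1]{LZ20} for this form of the conjecture, and to \cite[Ch.~8]{Rub00}, \cite{Buy10}, \cite{LLZ14} and \cite[\S\,3]{BLLV} for variants and consequences.

Exterior powers over integral group rings are known to be awkward. Rubin \cite[\S\,4]{Rub96} had already found a Stark element that does not lie in the exterior power of the units, and Popescu \cite{Pop04} studied the same phenomenon for function fields. Burns and Sano \cite{BS21} therefore replaced exterior powers by the larger \textit{exterior biduals}, in which they could construct Euler systems algebraically (see \cite{BSS} and \cite{Rig} for the resulting theory). Loeffler and Zerbes \cite[\S\S\,4, 6]{LZ20} point out that the conjectures may have to be modified accordingly. To our knowledge, however, it has remained open whether systems of the kind Perrin-Riou asked for exist. An individual example says nothing about this, since its denominator disappears on multiplying the whole system by a power of $p$.

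In this article we show that, under a mild condition on $T$, they do not exist in any rank greater than one.

\paragraph{Overview of results}
Let $p$ be any prime, and let $V$ be the rational representation spanned by $T$. An Euler system $c=(c_F)_F$ of rank $r$ will mean a system with values in the $r$-th exterior biduals, indexed by the finite extensions $F$ of $K$ inside a large abelian extension. We write $\den(c_F)$ for the least power of $p$ that multiplies $c_F$ into the image of the $r$-th exterior power.

We assume that $V$ is absolutely irreducible and is not a character of finite order. We also impose a condition on the image of Galois (see Hypotheses \ref{hyp}), which holds in each of the following cases:
\begin{itemize}
\item $V$ has a Hodge--Tate weight of multiplicity less than $r$;
\item $r>\dim V$, as happens for $r=d_-(T)$ whenever $K$ has two complex places;
\item $V$ satisfies the usual large image hypothesis of the Euler system method (with the standard choice of abelian extension).
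\end{itemize}

\begin{thmplain}[Thm.~\ref{main}]
Let $c$ be a non-zero Euler system of rank $r\geq2$. Then there is a $\delta>0$ such that
\[
\den(c_F)\geq [F:K]^{\delta}
\]
for fields $F$ of arbitrarily large degree. In particular, every Euler system of rank $r\geq 2$ with values in exterior powers consists of torsion elements.
\end{thmplain}

A torsion system cannot be related to a non-zero $L$-value. Perrin-Riou's conjecture is therefore false as formulated with exterior powers, and allowing bounded denominators does not repair it. This applies, for instance, to every elliptic curve without complex multiplication over a number field other than $\Q$. The version of the conjecture with exterior biduals is not affected.

The same conclusion holds for the Iwasawa-theoretic form of the definition, and this has the following consequence.

\begin{corplain}[Cor.~\ref{BF}]
Let $f$ and $g$ be newforms as in \cite{BLLV}. Assume that $V_f\otimes V_g$ is absolutely irreducible and that one of the Beilinson--Flach classes of tame level one is not torsion. Then the rank-two Euler system conjectured in \cite[\S\,3.5]{BLLV} does not exist.
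\end{corplain}

We also find that Rubin's example reflects a completely general phenomenon.

\begin{thmplain}[Thm.~\ref{stark}]
Let $K$ be any number field with $r\geq2$ archimedean places, and let $p$ be any prime. No fixed power of $p$ multiplies all the Rubin--Stark elements of rank $r$ over $K$ into the $p$-localised exterior powers of the $S$-units.
\end{thmplain}

The proofs rest on a result about norms (Theorem \ref{norms}). We construct extensions, tamely ramified at $k$ new primes, from which the norm of \textit{every} cohomology class vanishes to an order that grows linearly with $k$. In the simplest case the Euler factors at these primes have simple zeros, and this order is at least $k-s$ with $s$ independent of $k$. A wedge product of two norms then vanishes to order at least $2(k-s)$. The norm relation of an Euler system only allows order $k$, and this is a contradiction once $k$ is large.

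\section{Preliminaries on lattices and cohomology}

Throughout, $\Phi$ is a finite extension of $\Q_p$ with ring of integers $R$ and uniformiser $\varpi$.

\subsection{Exterior biduals and denominators}

Let $\cG$ be a finite abelian group and $M$ a finitely generated $R[\cG]$-module. Elements $f_1,\dots,f_r$ of $\Hom_{R[\cG]}(M,R[\cG])$ define a map
\[
f_1\wedge\dots\wedge f_r\colon\ \Phi\otimes_R\exprod^r_{R[\cG]}M\to\Phi[\cG],\qquad x_1\wedge\dots\wedge x_r\mapsto\det(f_i(x_j)).
\]

\begin{definition}
The \textit{exterior bidual} $\bidual^r_{R[\cG]}M$ is the set of $c\in\Phi\otimes_R\exprod^r_{R[\cG]}M$ that are sent into $R[\cG]$ by all these maps. The \textit{denominator} $\den(c)$ is the least power $p^\nu$, $\nu\geq0$, such that $p^\nu c$ lies in the image of $\exprod^r_{R[\cG]}M$.
\end{definition}

This is the lattice of \cite[\S\,1.2]{Rub96}, and it contains the image of the exterior power. Both lattices commute with finite extensions of $R$, so denominators are unchanged if we enlarge $R$.

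\begin{rk}\label{upper}
One always has $|\cG|^{2r}c\in\operatorname{im}\exprod^r M$ for $c\in\bidual^rM$. Indeed, let $\mathfrak M$ be the maximal order of $\Phi[\cG]$, and let $M'$ be the $\mathfrak M$-span of $M$ in $\Phi\otimes M$. This is a projective $\mathfrak M$-module. Since $|\cG|\mathfrak M\subseteq R[\cG]$, we have $|\cG|^rc\in\exprod^r_{\mathfrak M}M'$, and $|\cG|M'$ lies in the image of $M$.
\end{rk}

\subsection{Two vanishing results}

\begin{lem}\label{lie}
Let $W$ be a non-trivial irreducible continuous $\Phi$-representation of a profinite group $G$. If the kernel $Z$ of the action is central in $G$, then $H^1(G,W)=0$.
\end{lem}

\begin{proof}
We have $H^1(Z,W)^G=\Hom(Z,W^G)=0$, so we may assume that $Z=1$. Then $G$ is a $p$-adic Lie group, with Lie algebra $\g$ say. If $\g=0$, then $G$ is finite and there is nothing to prove. Otherwise $W^{\g}$ is a proper subrepresentation, and so is zero.

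The $\g$-module $W$ is faithful and, by Clifford's theorem, semisimple. Hence $\g$ is reductive. The cohomology of a reductive Lie algebra in a semisimple module without invariants vanishes \cite[Thm.~10]{HS53}, and $H^1(G,W)$ injects into $H^1(\g,W)$ by \cite[V.2.4.10]{Laz65}.
\end{proof}

\begin{lem}\label{local}
Let $\cF$ be a non-archimedean local field whose residue field has cardinality congruent to $1$ modulo $p^n$, where $n\geq1$. Let $Y$ be a finite unramified $G_\cF$-module killed by $p^n$, and let $p^t$ be the $p$-part of the order of Frobenius on $Y$. Suppose that $\cF\subseteq\cF'\subseteq\cF''$ are finite extensions such that
\begin{itemize}
\item the ramification index of $\cF'|\cF$ is divisible by $p^n$,
\item $\cF''|\cF'$ is unramified of degree $p^f$, with $f\geq n+t$.
\end{itemize}
Then $\cores\colon H^1(\cF'',Y)\to H^1(\cF,Y)$ is zero.
\end{lem}

\begin{proof}
Let $I$ be the common inertia group of $\cF'$ and $\cF''$, and let $\varphi$ be the Frobenius of $\cF'$. The $\varphi$-module $\Hom(I,Y)$ is isomorphic to $Y$. If $z\in H^1(\cF'',Y)$, then $z|_I$ is fixed by $\varphi^{p^f}$, and therefore by $\varphi^{p^t}$. The restriction of $z'=\cores_{\cF''|\cF'}(z)$ to $I$ is thus
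\[
\sum_{0\leq i<p^f}\varphi^i(z|_I)=p^{f-t}\sum_{0\leq i<p^t}\varphi^i(z|_I)=0 .
\]
So $z'$ is unramified. It is therefore the restriction of a class over the maximal unramified subextension $\cF_0$ of $\cF'|\cF$. Since $p^n$ divides $[\cF':\cF_0]$, its corestriction to $\cF_0$ vanishes.
\end{proof}

\section{Higher-rank Euler systems and tame norms}

\subsection{The set-up}

Fix a number field $K$ and a free $R$-module $T$ of rank $d$ with a continuous action of $G_K$. Put $V=\Phi\otimes_RT$ and $T^*=\Hom_R(T,R)$. Let $S$ be a finite set of places of $K$ that contains the archimedean and $p$-adic places, and outside which $T$ is unramified. We use the following notation.
\begin{itemize}
\item $K(T)$ and $K(T/p^n)$ are the fields cut out by $T$ and $T/p^n$, and $K_\infty$ is the cyclotomic $\Z_p$-extension of $K$.
\item $K(\q)$ is the maximal $p$-extension of $K$ in the ray class field modulo the prime $\q$, and $K(1)$ is the Hilbert $p$-class field.
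\item $\cK$ is an abelian extension of $K$ that contains $K_\infty$ and $K(\q)$ for all $\q\notin S$, and
\[
\cK'=\cK\big(\mu_{p^\infty},(\cO_K^\times)^{1/p^\infty}\big).
\]
\item For a finite extension $F$ of $K$ in $\cK$ we put $\cG_F=\Gal(F|K)$. We write $S(F)$ for the union of $S$ and the places that ramify in $F$, and set $H_F=H^1(\cO_{F,S(F)},T)$.
\item $G_{K,\Sigma}$ is the Galois group of the maximal extension of $K$ unramified outside $\Sigma$.
\item For $\q\notin S$ we write $\Fr_\q$ for the arithmetic Frobenius, and put
\[
P_\q(X)=\det(1-\Fr_\q^{-1}X\mid T^*(1))=\det(1-\Nm\q^{-1}\Fr_\q X\mid T).
\]
\end{itemize}
The inertia group at $\q$ in $\Gal(K(\q)|K)$ is $\Gamma_\q=\Gal(K(\q)|K(1))$. By class field theory it is the $p$-part of $(\cO_K/\q)^\times/\cO_K^\times$. It is therefore cyclic, and
\begin{equation}\label{gamma}
p^N\text{ divides }|\Gamma_\q|\quad\text{if $\q$ splits completely in }K\big(\mu_{p^N},(\cO_K^\times)^{1/p^N}\big).
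\end{equation}

\begin{definition}\label{defES}
An \textit{Euler system of rank $r$} is a family of elements $c_F\in\bidual^r_{R[\cG_F]}H_F$, indexed by the finite extensions $F$ of $K$ in $\cK$, such that for $F\subseteq F'$ one has
\begin{equation}\label{ES}
(\exprod^r\cores_{F'|F})(c_{F'})=\Big(\prod_{\q\in S(F')\setminus S(F)}P_\q(\Fr_\q^{-1})\Big)c_F
\end{equation}
in $\Phi\otimes_R\exprod^r_{R[\cG_F]}H^1(\cO_{F,S(F')},T)$.
\end{definition}

\begin{rk}
A family $c_F\in\exprod^r_{R[\cG_F]}H_F$ satisfying (\ref{ES}) gives an Euler system with $\den(c_F)=1$ for all $F$. In \cite{LZ20} the group $H^1(F,T)$ is used in place of $H_F$. The two groups agree if, for $\q\notin S$, no eigenvalue of $\Fr_\q$ on $V(-1)$ is a root of unity. This is so, for example, if $V$ is pure of weight different from $-2$. We treat the Iwasawa-theoretic definition in \S\,\ref{iw}.
\end{rk}

We fix an integer $r\geq2$, and assume the following for the rest of this section.

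\begin{hypotheses}\label{hyp}\mbox{}
\begin{enumerate}[label=(\arabic*)]
\item $V$ is absolutely irreducible and is not a character of finite order.
\item After a finite extension of $R$, the following holds for every $m\geq1$. There are an element $\tau\in G_{\cK'}$ and an eigenvalue $\alpha\in1+p^mR$ of $\tau$ on $V$ such that
\[
rb>a,
\]
where $a$ and $b$ are the multiplicities of $\alpha$ in the characteristic polynomial and the minimal polynomial of $\tau$, respectively.
\end{enumerate}
\end{hypotheses}

\begin{examples}\label{ex}
Assume that (1) holds. Then (2) holds in each of the following cases.
\begin{liste}
\item One has $r>d$. Here we may take $\tau=1$.
\item Some $\tau\in G_{\cK'}$ satisfies $0<\dim V/(\tau-1)V<r$. Here $\alpha=1$ has fewer than $r$ Jordan blocks, each of size at most $b$.

If $\cK$ is the compositum of $K_\infty$ and the fields $K(\q)$, it suffices that $\tau$ be trivial on $K(1)(\mu_{p^\infty},(\cO_K^\times)^{1/p^\infty})$. Indeed, the inertia groups at primes outside $S$ act trivially on this field and on $T$, and they topologically generate $\Gal(\cK|K(1)K_\infty)$. We can therefore modify $\tau$ so that it is trivial on $\cK$. This covers the hypothesis $\mathrm{Hyp}(K,V)$ of \cite[\S\,2.2]{Rub00}.
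\item $V$ is Hodge--Tate at some $p$-adic place and, for some embedding $\Phi\to\C_p$, has a Hodge--Tate weight of multiplicity less than $r$. We prove this in the Appendix.
\end{liste}
\end{examples}

The following is the main result of this article.

\begin{thm}\label{main}
Let $c$ be a non-zero Euler system of rank $r$. Then there are a real number $\delta>0$ and finite extensions $L_n$ of $K$ in $\cK$, with $[L_n:K]\to\infty$, such that
\[
\den(c_{L_n})\geq[L_n:K]^\delta .
\]
In particular, if elements $c_F\in\exprod^r_{R[\cG_F]}H_F$ satisfy (\ref{ES}), then they are all $R$-torsion.
\end{thm}

\begin{rk}\mbox{}
\begin{liste}
\item By Remark \ref{upper}, the bound is best possible apart from the value of $\delta$.
\item Irreducibility cannot be omitted. If $c$ and $c'$ are classical Euler systems for $T$ and $T'$, then $(c_F\wedge c'_F)_F$ is a system of rank two for $T\oplus T'$ without denominators. We do not know whether Hypothesis \ref{hyp}\,(2) can be omitted.
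\item The proof uses primes of norm $1$ modulo $p^n$ to create additional variables. This device goes back to Kolyvagin and to Taylor and Wiles \cite{TW95}; see \cite{Swe} and \cite{KN} for recent uses in Iwasawa theory. The choice of primes by Chebotarev's theorem adapts the arguments of \cite[Ch.~5]{Rub00} and \cite[\S\,3.6]{MR04}. Lowering the rank by compatible functionals is due to Rubin \cite[\S\,6]{Rub96} and Perrin-Riou \cite{PR98}.
\end{liste}
\end{rk}

The proof occupies the rest of this section. We enlarge $R$ whenever this is convenient.

\subsection{Reduction to rank zero}

Let $A$ be $\Phi$, or a commutative $R$-algebra that is finitely generated as an $R$-module. Given a character $\kappa\colon\cG_F\to A^\times$, we write $T_A$ for $T\otimes_RA$ with $\sigma\in G_K$ acting as $\sigma\otimes\kappa(\sigma)^{-1}$. We also write $\kappa$ for the induced ring homomorphism $R[\cG_{F'}]\to A$, for any $F'\supseteq F$.

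For the tautological character of $\cG_F$, Shapiro's lemma gives an identification of $R[\cG_F]$-modules
\[
H_F=H^1(G_{K,S(F)},T_{R[\cG_F]}),
\]
under which corestriction is induced by the projection of group rings. The map to $H^1(G_{K,S(F)},T_A)$ induced by $\kappa$ is
\begin{equation}\label{shapiro}
\kappa_*(x)=\cores_{F|K}(x\otimes1).
\end{equation}

\paragraph{Evaluation functionals}
An element $\sigma\in G_{\cK K(T)}$ acts trivially on every $T_A$. Together with any $\mu\in T^*$ it therefore defines $A$-linear maps
\[
f\colon H^1(K,T_A)\to A,\qquad x\mapsto(\mu\otimes1)(x(\sigma)),
\]
which commute with change of $A$. We call such an $f$ an \textit{evaluation functional}.

Given evaluation functionals $f_1,\dots,f_r$ and an Euler system $c$ of rank $r$, we put
\[
\theta_F=(f_1\wedge\dots\wedge f_r)(c_F)\in R[\cG_F].
\]
By (\ref{ES}), the projection $R[\cG_{F'}]\to R[\cG_F]$ sends
\begin{equation}\label{theta}
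\theta_{F'}\mapsto\Big(\prod_{\q\in S(F')\setminus S(F)}P_\q(\Fr_\q^{-1})\Big)\theta_F .
\end{equation}

\begin{prop}\label{ramified}
Suppose that $c\neq0$. After enlarging $R$, one can choose $f_1,\dots,f_r$, a field $F_0$ and a character $\chi\colon\cG_{F_0}\to R^\times$ such that $\chi$ is ramified at a prime outside $S$ and $\chi(\theta_{F_0})\neq0$.
\end{prop}

\begin{proof}
Choose $F$ and a character $\psi$ of $\cG_F$ such that $c_F$ has non-zero image in the space $\exprod^r_\Phi H^1(G_{K,S(F)},V(\psi^{-1}))$. The group $G=\Gal(\cK K(T)|K)$ embeds into $\Gal(\cK|K)\times\mathrm{GL}(V(\psi^{-1}))$, so the kernel of its action on $V(\psi^{-1})$ is central. Lemma \ref{lie} and Hypothesis \ref{hyp}\,(1) now give $H^1(G,V(\psi^{-1}))=0$. Hence no non-zero class vanishes on $G_{\cK K(T)}$, and the evaluation functionals span the dual of $H^1(G_{K,S(F)},V(\psi^{-1}))$. We may therefore choose $f_1,\dots,f_r$ with $\theta_F\neq0$.

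Suppose that for this choice there is no pair $(F_0,\chi)$ as in the statement. Let $F_j$ be the layers of $FK_\infty|F$. Since $S(F_j)=S(F)$, the elements $\theta_{F_j}$ define a non-zero element $\theta_\infty$ of $\Lambda=R[[\Gal(FK_\infty|K)]]$.

Given $N\geq1$, use (\ref{gamma}) to choose $\q\notin S(F)$ such that $p^N$ divides $|\Gamma_\q|$. The inertia group $I$ at $\q$ in $\cG_{F_jK(\q)}$ is isomorphic to $\Gamma_\q$. By assumption, every character that is non-trivial on $I$ kills $\theta_{F_jK(\q)}$. This element is thus fixed by $I$, and so is a multiple of $\sum_{g\in I}g$. Applying (\ref{theta}) and passing to the limit over $j$, we obtain
\[
P_\q(\Fr_\q^{-1})\,\theta_\infty\in p^N\Lambda .
\]

We claim that $P_\q(\Fr_\q^{-1})$ is a non-zero-divisor in $\Lambda/\varpi$. As $P_\q(0)=1$, the reduction of $P_\q$ divides $X^e-1$ for some $e\geq1$. The element $\Fr_\q$ has infinite order in $\Gal(K_\infty|K)$. After replacing $e$ by a multiple, $\Fr_\q^{-e}$ therefore generates an open subgroup of $\Gal(FK_\infty|K)$ isomorphic to $\Z_p$. Then $\Lambda/\varpi$ is free over the power series ring in $\Fr_\q^{-e}-1$, which proves the claim.

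It follows that $\theta_\infty\in p^N\Lambda$. Since $N$ was arbitrary, this contradicts $\theta_\infty\neq0$.
\end{proof}

\subsection{Norms from tamely ramified extensions}

In this subsection no Euler system is involved. We fix a finite extension $F_0$ of $K$ in $\cK$ and a character $\chi\colon\cG_{F_0}\to R^\times$ that is ramified at a prime $\p\notin S$. We also fix an element $\sigma_\p$ of an inertia group at $\p$ such that $\zeta=\chi(\sigma_\p)\neq1$. Note that $\zeta-1$ divides $p$ in $R$. Finally, we put
\begin{equation}\label{s}
s=2d+\dim_{R/\varpi}H^1(G_{K,S(F_0)},\overline W),\qquad\text{where }\overline W=(T/\varpi)(\chi^{-1}).
\end{equation}

\begin{thm}\label{norms}
Let $\tau\in G_{\cK'}$. Let $\alpha\in1+p^2R$ be an eigenvalue of $\tau$ on $V$, of multiplicity $b$ in the minimal polynomial. Fix integers $k>s$ and $D\geq1$, and put
\[
B=(R/p^n)[y_1,\dots,y_k]/(y_1,\dots,y_k)^D,\qquad\fa=(y_1,\dots,y_k)\subseteq B .
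\]
There is an integer $C\geq 1$ such that, for every large $n$, there are finite extensions $F_0\subseteq E\subseteq L$ in $\cK$ and a character $\kappa\colon\cG_E\to B^\times$ with the following properties.
\begin{liste}
\item One has $\kappa\equiv\chi$ modulo $(\alpha-1)B+\fa$, and $p^n\leq[L:K]\leq Cp^{(6k+3)n}$.
\item The set $S(E)\setminus S(F_0)$ consists of $k+1$ primes $\fl_0,\dots,\fl_k$. Each $\Fr_{\fl_i}$ acts trivially on $\mu_{p^n}$ and on $T/p^n$, and $\chi(\Fr_{\fl_i})=\zeta$.
\item The set $S(L)\setminus S(E)$ consists of $k$ primes $\q_1,\dots,\q_k$. Each $\Fr_{\q_i}$ acts trivially on $\mu_{p^n}$ and as a conjugate of $\tau$ on $T/p^n$, and $\kappa(\Fr_{\q_i})=\alpha(1+y_i)$.
\item For every $x\in H_L$ and every evaluation functional $f$ one has
\[
p^C\kappa(f(x))\in\fa^{\,b(k-s)} .
\]
\end{liste}
\end{thm}

\noindent\textit{Proof of Theorem \ref{norms}:}
In this proof a \textit{constant} is a number that does not depend on $n$. We put $N=3n$, and we write $u$ for the automorphism $\alpha^{-1}\tau$ of $T$. By the definition of $b$, we may fix $\lambda_0\in T^*$ such that
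\[
\lambda_0\circ(u-1)^b=0\qquad\text{and}\qquad\lambda:=\lambda_0\circ(u-1)^{b-1}\neq0 .
\]

\paragraph{The field $E$}
Fix a finite set $S_0$ of primes that generates the class group of $K$ and does not contain $\p$. Let $U$ be the group of $S_0$-units. The field $K(T/p^n)(\mu_{p^N},U^{1/p^N})$ is unramified at $\p$, so $\sigma_\p$ acts trivially on it. By Chebotarev's theorem there are distinct primes $\fl_0,\dots,\fl_k$ outside $S(F_0)\cup S_0$ that split completely in this field and have Frobenius $\sigma_\p$ in $\cG_{F_0}$.

The quotient of the ray class group modulo $\fl_i$ by the classes of $S_0$ is $(\cO_K/\fl_i)^\times/U$. This group is cyclic of order divisible by $p^N$. Hence $K(\fl_i)$ contains a cyclic extension $M_i$ of $K$ of degree $p^N$ that is totally ramified at $\fl_i$. We set $E=F_0M_0\cdots M_k$. Consideration of inertia groups shows that
\[
\cG_E=\cG_{F_0}\times\cG_{M_0}\times\dots\times\cG_{M_k}.
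\]
Choose $\gamma_i$ in an inertia subgroup of $G_K$ at $\fl_i$ that restricts to a generator of $\cG_{M_i}$. Define $\kappa$ to be $\chi$ on the first factor, and put
\[
\kappa(\gamma_0)=\alpha,\qquad\kappa(\gamma_i)=1+y_i\quad(1\leq i\leq k).
\]
For large $n$ these elements of $B^\times$ have order dividing $p^N$, so $\kappa$ is well defined. This gives (b) and the congruence in (a).

\paragraph{Functionals in general position}
Let $W=T_{B/\fa}$. This module is unramified outside $\Sigma_0=S(F_0)\cup\{\fl_0\}$, and we put
\[
H=H^1(G_{K,\Sigma_0},W)\ \subseteq\ H'=H^1(G_{K,S(E)},W).
\]
If $\sigma\in G_K$ acts on $W$ as $u$, then $x\mapsto\lambda(x(\sigma))$ is a well-defined map $H'\to R/p^n$, because $\lambda\circ(u-1)=0$.

Let $\Omega=\cK'K(T)$. The group $G_\Omega$ acts trivially on $T_B$. For $1\leq i\leq k$, every element of $G_\Omega\,\tau\gamma_0\gamma_i$ thus acts on $T_B$ as $u\otimes(1+y_i)^{-1}$, and on $W$ as $u$.

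\begin{lem}\label{position}
There are a constant $C_1$ and elements $\sigma_i\in G_\Omega\,\tau\gamma_0\gamma_i$, for $1\leq i\leq k$, with the following property. If $x\in H'$ satisfies $\lambda(x(\sigma_i))=0$ for $s+1$ distinct indices $i$, then $p^{C_1}x=0$.
\end{lem}

\begin{proof}
We first show that $pH'\subseteq H$. Restriction to the inertia groups $I_{\fl_i}$ embeds $H'/H$ into the sum, over $1\leq i\leq k$, of the Frobenius invariants of $\Hom(I_{\fl_i},W)$. By (b), $\Fr_{\fl_i}$ acts on this module as a scalar congruent to $\zeta^{-1}$ modulo $p^2$. Since $\zeta-1$ divides $p$, its invariants are killed by $p$.

Next we show that $H$ is generated by $s$ elements. Multiplication by $\varpi$ on $H$ is the composite of the maps induced by $W\to\varpi W$ and $\varpi W\to W$. Both $W[\varpi]$ and $W/\varpi W$ are isomorphic to $\overline W$. Hence
\[
\dim H/\varpi H=\dim H[\varpi]\leq\dim H^1(G_{K,\Sigma_0},\overline W)+\dim H^0(K,\overline W)\leq s ,
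\]
because allowing ramification at $\fl_0$ increases the dimension of $H^1$ by at most $d$. It follows that every submodule of $H^\vee=\Hom_R(H,R/p^n)$ is generated by $s$ elements.

For $g\in G_\Omega$, define $e_g\in H^\vee$ by $e_g(x)=\lambda(x(g))$. As $V$ is irreducible, there is a constant $C_2$ such that the $G_K$-conjugates of $\lambda$ span a module containing $p^{C_2}T^*$. Suppose that $x\in H$ is killed by all the $e_g$. The set $x(G_\Omega)\subseteq W$ is $G_K$-stable and is killed by $\lambda$. It is therefore killed by all conjugates of $\lambda$, and so by $p^{C_2}$. Thus $p^{C_2}x$ lies in $H^1(\Gal(\Omega|K),W)$.

Now $\Omega$ is the compositum of the abelian extension $\cK$ and a Galois extension that is unramified at $\p$. Hence $\sigma_\p$ is central in $\Gal(\Omega|K)$. It acts on $W$ as $\zeta^{-1}$, so Sah's lemma shows that $H^1(\Gal(\Omega|K),W)$ is killed by $\zeta-1$. We conclude that $p^{C_2+1}x=0$.

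By Nakayama's lemma we can choose $g_1,\dots,g_s\in G_\Omega$ such that $e_{g_1},\dots,e_{g_s}$ generate the $R$-span of all the $e_g$. We define
\[
\sigma_i=g_1^{\,i}\,g_2^{\,i^2}\cdots g_s^{\,i^s}\cdot\tau\gamma_0\gamma_i .
\]
For $i\geq1$ the element $\gamma_i$ is trivial in $G_{K,\Sigma_0}$. For $x\in H$ we therefore have
\[
\lambda(x(\sigma_i))=\lambda(x(\tau\gamma_0))+\sum_{j=1}^s i^j\,e_{g_j}(x).
\]
Let $x\in H'$ be as in the statement, and apply this formula to $px\in H$. We obtain $s+1$ linear equations whose determinant $\Delta$ is a Vandermonde determinant in distinct integers between $1$ and $k$. Hence $e_{g_j}(\Delta px)=0$ for all $j$, and so $p^{C_2+2}\Delta x=0$. As $\Delta$ is a non-zero integer bounded in terms of $k$, the lemma follows.
\end{proof}

\paragraph{The field $L$}
There are only finitely many continuous cocycles $G_{K,S(E)}\to T_B$. Let $K'$ be a finite Galois extension of $K$ through whose Galois group they all factor, and which contains $E$ and $K(T/p^n)(\mu_{p^N},(\cO_K^\times)^{1/p^N})$. Choose distinct primes $\q_1,\dots,\q_k$ outside $S(E)$, unramified in $K'$, such that a Frobenius element at $\q_i$ agrees with $\sigma_i$ on $K'$. Each $\sigma_i$ fixes $\mu_{p^\infty}$ and $(\cO_K^\times)^{1/p^\infty}$, so $p^N$ divides $|\Gamma_{\q_i}|$ by (\ref{gamma}).

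Let $M_i'$ be the maximal subextension of $K(\q_i)|K$ of exponent dividing $p^N$, and put $h=[K(1):K]$. The cyclic group $\Gamma_{\q_i}$ has index $h$ in $\Gal(K(\q_i)|K)$. For large $n$ it follows that $[M_i':K]\leq hp^N$, that the ramification index of $\q_i$ in $M'_i$ is divisible by $p^N/h$, and that its residue degree divides $h$. The field
\[
L=E\,M_1'\cdots M_k'
\]
therefore satisfies (a) and (c).

\begin{lem}\label{trivial}
For large $n$ the following holds. For every $x\in H_L$, the class $z=\kappa_*(x)$ belongs to $H^1(G_{K,S(E)},T_B)$, and any cocycle representing it satisfies $z(\sigma_i)\in(\sigma_i-1)T_B$ for $1\leq i\leq k$.
\end{lem}

\begin{proof}
We apply Lemma \ref{local} to $Y=T_B$ and the completions $\cF\subseteq\cF'\subseteq\cF''$ of $K\subseteq M_i'\subseteq M_i'M_i$ at $\q_i$.

The Frobenius acts on $Y$ as $u\otimes(1+y_i)^{-1}$. This is the reduction modulo $p^n$ of a fixed automorphism of a fixed finitely generated $\Z_p$-module. The $p$-part of its order is therefore at most $p^{n+C_3}$ for a constant $C_3$.

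The prime $\q_i$ is inert in $M_i$, since its Frobenius there is $\gamma_i$. Hence $\cF''|\cF'$ is unramified of $p$-power degree at least $p^N/h$. For large $n$ we have $p^N/h\geq p^{2n+C_3}$, and so the corestriction from $\cF''$ to $\cF$ vanishes.

By (\ref{shapiro}), the localisation of $z$ at $\q_i$ is a sum of corestrictions from completions of $L$, each of which contains $\cF''$. So $z$ is trivial at every $\q_i$. In particular it is unramified at these primes, which is the first claim. The second then follows from the choice of $K'$.
\end{proof}

\paragraph{The order of vanishing}
It remains to prove (d). Let $x\in H_L$ and $z=\kappa_*(x)$. For a subset $I\subseteq\{1,\dots,k\}$ of cardinality $s+1$, we put
\[
J_I=(y_i^{\,b}: i\in I)\subseteq B,\qquad A=B/J_I .
\]
For $i\in I$ we define an $A$-linear map
\[
\lambda_i=\sum_{j=0}^{b-1}\big(\lambda_0\circ(u-1)^{b-1-j}\big)\otimes y_i^{\,j}\colon\ T_A\to A .
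\]
On $T_A$ we have $\sigma_i-1=(1+y_i)^{-1}(u-1-y_i)$, and
\[
\lambda_i\circ(u-1-y_i)=\lambda_0\circ(u-1)^b-y_i^{\,b}\lambda_0=0 .
\]
Hence $\lambda_i$ kills $(\sigma_i-1)T_A$. By Lemma \ref{trivial}, any cocycle $z'\colon G_{K,S(E)}\to T_A$ that represents a multiple of the image of $z$ therefore satisfies
\begin{equation}\label{kill}
\lambda_i(z'(\sigma_i))=0\qquad\text{for all }i\in I .
\end{equation}

The ring $A$ is free over $R/p^n$ on a set of monomials. Ordering them by degree gives a chain of ideals
\[
A=A_0\supset A_1\supset\dots\supset A_t=0,\qquad A_j/A_{j+1}\cong B/\fa ,
\]
whose length $t$ is at most the constant $D^k$. The map $\lambda_i$ sends $T\otimes A_j$ to $A_j$, and it induces $\lambda$ on the quotient $T\otimes(A_j/A_{j+1})\cong W$.

We claim that the image of $p^{jC_1}z$ in $H^1(G_{K,S(E)},T_A)$ is represented by a cocycle $z_j$ with values in $T\otimes A_j$. This is clear for $j=0$. Given $z_j$, its reduction modulo $T\otimes A_{j+1}$ defines a class in $H'$. By (\ref{kill}) and Lemma \ref{position}, this class is killed by $p^{C_1}$. Thus $p^{C_1}z_j$ is cohomologous to a cocycle with values in $T\otimes A_{j+1}$, which proves the claim.

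It follows that $p^Cz$ has trivial image in $H^1(G_{K,S(E)},T_A)$ for any $C\geq D^kC_1$. For every evaluation functional $f$, and every $I$, we therefore have
\[
p^C\kappa(f(x))=p^Cf(z)\in J_I .
\]
Each $J_I$ is spanned by a subset of the monomial basis of $B$, so the same is true of their intersection. A monomial that lies in every $J_I$ has at most $s$ exponents smaller than $b$, and so has degree at least $b(k-s)$. This proves (d), and completes the proof of Theorem \ref{norms}.\qed

\subsection{The growth of denominators}

\noindent\textit{Proof of Theorem \ref{main}:}
Choose $f_1,\dots,f_r$, $F_0$ and $\chi$ as in Proposition \ref{ramified}, and enlarge $R$ as in Hypothesis \ref{hyp}\,(2). Let $\zeta$ and $s$ be as in the previous subsection. We put
\[
k=(d+1)s+1,\qquad\eta=(1-\zeta^{-1})^{d(k+1)}\chi(\theta_{F_0})\neq0 ,
\]
and fix $m\geq2$ such that $\eta\notin p^mR$. Let $\tau$, $\alpha$, $a$ and $b$ be given by Hypothesis \ref{hyp}\,(2) for this $m$, and set $D=ka+1$. Since $rb\geq a+1$ and $a\leq d$, we have
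\begin{equation}\label{count}
rb(k-s)\geq(a+1)(k-s)=ka+k-(a+1)s\geq D .
\end{equation}
We apply Theorem \ref{norms} for large $n\geq m$, and compute $\kappa(\theta_L)$ in two ways.

Write $\den(c_L)=p^\nu$. Then $p^\nu\theta_L$ is a sum of determinants $\det(f_i(x_j))$ of size $r$, with $x_j\in H_L$. By Theorem \ref{norms}\,(d) and (\ref{count}), we obtain
\begin{equation}\label{first}
p^{\nu+rC}\kappa(\theta_L)\in\fa^{\,rb(k-s)}=0 .
\end{equation}

On the other hand, Theorem \ref{norms}\,(c) gives
\[
\kappa\big(P_{\q_i}(\Fr_{\q_i}^{-1})\big)=\det\big(1-(1+y_i)^{-1}\alpha^{-1}\tau\mid T\big)\equiv\beta\,y_i^{\,a}\pmod{y_i^{\,a+1}}.
\]
Here $\beta=\prod(1-\alpha'/\alpha)$, where the product runs over the eigenvalues $\alpha'\neq\alpha$ of $\tau$, counted with multiplicity. This is a non-zero element of $R$ that does not depend on $n$. Let $\vartheta\in R/p^n$ be the constant term of $\kappa(\theta_E)$. Since $\fa^{ka+1}=0$, the relation (\ref{theta}) for $L|E$ yields
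\begin{equation}\label{second}
\kappa(\theta_L)=\beta^k\,\vartheta\cdot y_1^{\,a}\cdots y_k^{\,a}.
\end{equation}
The monomial on the right belongs to the monomial basis of $B$. Comparing (\ref{first}) and (\ref{second}), we find that
\[
p^{\nu+rC}\beta^k\,\vartheta=0\quad\text{in }R/p^n .
\]

Finally, parts (a) and (b) of Theorem \ref{norms} and the relation (\ref{theta}) for $E|F_0$ show that
\[
\vartheta\equiv\chi(\theta_E)=\chi(\theta_{F_0})\prod_{i=0}^kP_{\fl_i}(\zeta^{-1})\equiv\eta\not\equiv0\pmod{p^m}.
\]
Hence $\nu\geq n-C'$ for a constant $C'$ that does not depend on $n$. As $p^n\leq[L:K]\leq Cp^{(6k+3)n}$, the fields $L_n=L$, for large $n$, satisfy the conclusion with any $\delta<1/(6k+3)$.\qed

\section{Applications to arithmetic}

\subsection{Elliptic curves}

Let $A$ be an elliptic curve over $K$ with $\End_K(A)=\Z$, and let $T=T_pA$. Here $d_-(T)=[K:\Q]$, and $H_F=H^1(F,T)$ because $V$ is pure of weight $-1$.

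\begin{cor}
Let $r\geq2$. Every family $c_F\in\exprod^r_{\Z_p[\cG_F]}H^1(F,T_pA)$ that satisfies (\ref{ES}) consists of torsion elements. In particular, if $K\neq\Q$, there is no non-torsion system of the rank predicted by \cite[Conj.~4.1]{LZ20}.
\end{cor}

\begin{proof}
The representation $V$ is absolutely irreducible by Faltings' theorem, and its Hodge--Tate weights have multiplicity one. Theorem \ref{main} therefore applies by Example \ref{ex}\,(c).
\end{proof}

\subsection{Euler--Iwasawa systems and Rankin--Selberg products}\label{iw}

Let $K=\Q$ and suppose that $2\in S$. For a square-free integer $m$ prime to $S$ we put
\[
\Lambda_m=R[[\Gal(\Q(\mu_{mp^\infty})|\Q)]],\qquad\mathbb H_m=\varprojlim\nolimits_nH_{\Q(\mu_{mp^n})},
\]
and we take $\cK$ to be the union of the fields $\Q(\mu_{mp^\infty})$. Following \cite{PR98} and \cite[Def.~3.1.1]{BLLV}, an \textit{Euler--Iwasawa system} of rank $r$ is a family $c_m\in\exprod^r_{\Lambda_m}\mathbb H_m$ such that $c_{m\ell}$ corestricts to $P_\ell(\Fr_\ell^{-1})c_m$ for every prime $\ell\nmid m$ outside $S$. We call an element of a $\Lambda_m$-module \textit{torsion} if it is killed by a non-zero-divisor.

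\begin{prop}\label{EI}
If Hypotheses \ref{hyp} hold, then every Euler--Iwasawa system of rank $r\geq2$ consists of torsion elements.
\end{prop}

\begin{proof}
For $F\subset\cK$, let $m$ be the product of the primes outside $S$ that ramify in $F$. Then $F\subset\Q(\mu_{mp^\infty})$, and we let $c_F\in\exprod^rH_F$ be the image of $c_m$. These elements satisfy (\ref{ES}), so they are $R$-torsion by Theorem \ref{main}.

Suppose that some $c_m$ is not torsion. After enlarging $R$, the ring $\Lambda_m[1/p]$ is a finite product of copies of the principal ideal domain $R[[\gamma-1]][1/p]$. By Weierstrass preparation there is then a character $\psi$ of finite order such that $c_m$ has non-zero image in $\exprod^r_\Phi(\mathbb H_m\otimes_{\Lambda_m,\psi}\Phi)$. Here we have enlarged $\Phi$ to contain the values of $\psi$. The long exact sequence for multiplication by $\gamma-\psi(\gamma)$ shows that $\mathbb H_m\otimes_{\Lambda_m,\psi}\Phi$ injects into $H^1(\Q,V(\psi^{-1}))$. Hence $c_{\Q(\mu_{mp^n})}$ is not $R$-torsion for large $n$, which is a contradiction.
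\end{proof}

Now let $p$ be odd. Let $f$ and $g$ be newforms of weights $k_f+2,\,k_g+2\geq2$ and levels prime to $p$, which are non-ordinary at $p$ and satisfy the standing assumptions of \cite{BLLV}. Let $T$ be the lattice in $V=V_f^*\otimes V_g^*$ used there. Strengthening a conjecture of Lei, Loeffler and Zerbes \cite{LLZ14}, B\"uy\"ukboduk, Lei, Loeffler and Venkat \cite[\S\,3.5]{BLLV} predict an Euler--Iwasawa system $(\mathrm{BF}_m)_m$ of rank two for $T$. Its images under four linear rank-lowering maps should be the four systems of Beilinson--Flach classes $\mathrm{BF}_{\lambda,\mu,m}$.

\begin{cor}\label{BF}
If $V$ is absolutely irreducible and one of the classes $\mathrm{BF}_{\lambda,\mu,1}$ is not torsion, then no such system $(\mathrm{BF}_m)_m$ exists.
\end{cor}

\begin{proof}
The Hodge--Tate weights of $V$ are $0$, $k_f+1$, $k_g+1$ and $k_f+k_g+2$, and the first of these has multiplicity one. By Example \ref{ex}\,(c) we may apply Proposition \ref{EI} to the classes with $m$ odd. So $\mathrm{BF}_1$ would be torsion, and so would its four images.
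\end{proof}

\begin{rk}
The corollary concerns the family of all tame levels. It does not rule out an integral class $\mathrm{BF}_m$ for any single value of $m$.
\end{rk}

\subsection{Stark elements}

Let $K$ be a number field with $r\geq2$ archimedean places, and let $S_1$ be the set of its archimedean and $p$-adic places. Fix a finite set $\Sigma$ of primes, disjoint from $S_1$, that contains two primes of different residue characteristic. Let $\cK$ be the maximal abelian extension of $K$ that is unramified at $\Sigma$ and in which all archimedean places split completely. Fix places $w_1,\dots,w_r$ of $\cK$ above the archimedean places of $K$, and a place $w_0$ above $p$.

For a finite extension $F$ of $K$ in $\cK$, let $\Theta_F(s)$ be the equivariant $L$-function of $F|K$, truncated at $S_1(F)$ and modified at $\Sigma$. The \textit{Rubin--Stark element}
\[
\varepsilon_F\in\mathbb R\otimes_\Z\exprod^r_{\Z[\cG_F]}\cO^\times_{F,S_1(F)}
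\]
is the element that the Dirichlet regulator sends to $\lim_{s\to0}s^{-r}\Theta_F(s)\cdot\bigwedge_{i=1}^r(w_i-w_0)$. Rubin's conjecture \cite[Conj.~B$'$]{Rub96} predicts that it is rational and lies in the exterior bidual of the $(S_1(F),\Sigma)$-units.

\begin{thm}\label{stark}\mbox{}
\begin{liste}
\item For every $\nu\geq0$ there is a field $F$ such that $p^\nu\varepsilon_F$ does not lie in the image of $\Z_{(p)}\otimes\exprod^r_{\Z[\cG_F]}\cO^\times_{F,S_1(F)}$.
\item If Rubin's conjecture holds for all $F$, then there is a $\delta>0$ such that the $p$-part of the denominator of $\varepsilon_F$ is at least $[F:K]^\delta$ for fields $F$ of arbitrarily large degree.
\end{liste}
\end{thm}

\begin{proof}
Take $T=\Z_p(1)$ and $S=S_1\cup\Sigma$. Hypotheses \ref{hyp} hold by Example \ref{ex}\,(a). We have $P_\q(X)=1-X$, and $H_F=\Z_p\otimes\cO^\times_{F,S(F)}$ by Kummer theory. The elements $\varepsilon_F$ satisfy (\ref{ES}) by \cite[Prop.~6.1]{Rub96}.

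They are not all zero. Indeed, a faithful character of a high layer of $K_\infty$ is non-trivial on the decomposition group of every $p$-adic place, so its $S_1$-truncated $L$-function vanishes to order exactly $r$ at $s=0$.

If (a) failed for some $\nu$, then $(p^\nu\varepsilon_F)_F$ would be a non-zero Euler system with all denominators equal to one. This contradicts Theorem \ref{main}. Under Rubin's conjecture $(\varepsilon_F)_F$ is itself a non-zero Euler system, and (b) follows from the same theorem, since enlarging the group of units can only decrease denominators.
\end{proof}

\appendix
\section{Appendix: Hodge--Tate weights and the image of Galois}

In this appendix we justify Example \ref{ex}\,(c). We assume that $V$ is absolutely irreducible. Let $G$ and $G'$ be the images of $G_K$ and $G_{\cK'}$ in $\mathrm{GL}(V)$, and let $\g'\subseteq\g\subseteq\End_\Phi(V)$ be their Lie algebras over $\Q_p$.

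\begin{lem}\label{scalars}
One has $\g\subseteq\g'+\Phi\cdot\mathrm{id}$.
\end{lem}

\begin{proof}
In characteristic zero, tensor products of semisimple representations are semisimple. Hence $\g$ is a semisimple $\Q_p[G]$-module, and we can write $\g=\g'\oplus\mathfrak z$ with $\mathfrak z$ stable under $G$.

The group $\Gal(\cK'|K)$ is an extension of the abelian group $\Gal(\cK(\mu_{p^\infty})|K)$ by an abelian pro-$p$ group, on which $G_K$ acts through the cyclotomic character $\chi_{\mathrm{cyc}}$. So $\mathfrak z\cong\operatorname{Lie}(G/G')$ is a sum of copies of $\Q_p$ and $\Q_p(1)$.

Suppose that $X\in\End_\Phi(V)$ satisfies $\sigma X\sigma^{-1}=\chi_{\mathrm{cyc}}(\sigma)X$ for all $\sigma\in G_K$. Taking determinants shows that $X$ is not invertible. Its kernel is $G$-stable, so $X=0$. Thus $G$ acts trivially on $\mathfrak z$, and $\mathfrak z$ consists of scalars by Schur's lemma.
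\end{proof}

\begin{prop}
Suppose that $V$ is Hodge--Tate at a $p$-adic place and that, for some embedding $\iota\colon\Phi\to\C_p$, it has a Hodge--Tate weight of multiplicity less than $r$. Then Hypothesis \ref{hyp}\,(2) holds.
\end{prop}

\begin{proof}
By Sen's theorem \cite[Thm.~1]{Sen73}, the operator that multiplies each Hodge--Tate summand by its weight lies in $\C_p\otimes_{\Q_p}\g$. Project this operator to $\End(\C_p\otimes_{\Phi,\iota}V)$ and apply Lemma \ref{scalars}. We find that some element of the $\C_p$-span of $\g'$ has an eigenvalue of multiplicity less than $r$.

The monic polynomials of degree $d$ all of whose roots have multiplicity at least $r$ form a Zariski closed set. Indeed, this set is a finite union of images of finite morphisms $(x_j)_j\mapsto\prod_j(X-x_j)^{m_j}$. Since $\g'$ is Zariski dense in its $\C_p$-span, some $X\in\g'$ has an eigenvalue $\xi$ of multiplicity $a<r$.

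Enlarge $\Phi$ so that it contains $\xi$. For large $j$, the automorphism $\exp(p^jX)$ is the image of some $\tau\in G_{\cK'}$, and it has the eigenvalue $\alpha=\exp(p^j\xi)$ with multiplicity $a$. These eigenvalues tend to $1$ as $j\to\infty$, and $rb\geq r>a$.
\end{proof}

\end{document}
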